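# A polynomial bound on stable Andrews–Curtis moves for thickenable presentations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a thickenable balanced presentation of the trivial group of length $\ell$ can be trivialised by $O(\ell^{10})$ stable Andrews–Curtis moves. The best previous bound, due to Lackenby, was doubly exponential.

## 1. Introduction

We follow the conventions of [L1]. Relators are words, not necessarily reduced, and the *length* of a presentation is their total length. The *Andrews–Curtis moves* are:

- (0) insert or delete $xx^{-1}$ or $x^{-1}x$ in a relator, where $x$ is a generator;
- (1) invert a relator;
- (2) multiply a relator on either side by another relator;
- (3) conjugate a relator by a generator or its inverse.

The *stable* moves also include:

- (4) add a new generator $y$ together with the relator $y$, or do the reverse.

Let $AC(P)$ be the least number of moves (0)–(3) taking $P$ to a standard presentation $\langle x_1,\dots,x_g\mid x_1,\dots,x_g\rangle$. Let $SAC(P)$ be the least number of moves (0)–(4) taking $P$ to $\langle x\mid x\rangle$. A presentation is *thickenable* if its 2-complex embeds in a 3-manifold. We work in the PL category.

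**Previous results.** For general trivialisable presentations, Bridson [Br] and Lishak [Li] showed that no tower of exponentials of fixed height bounds $SAC(P)$ in terms of the length. Thickenable balanced presentations of the trivial group are stably trivialisable by the Poincaré conjecture, and Ivanov [I] asked for a bound on the number of moves. The best bound I know of is Lackenby's [L1]:
$$SAC(P)\le 2^{2^{c\ell^2}},\qquad c=2\cdot 10^6 .$$
He also proves a bound $2^{O(\ell^2)}$ for a larger set of moves. He notes that a polynomial bound on Pachner moves for $S^3$, if one holds, would reduce his bound on $SAC(P)$ to a single exponential.

**New results.** We obtain a polynomial bound unconditionally, for the original moves. Throughout, $C$ and all implied constants are absolute.

**Theorem 1.** *If $P$ is a thickenable balanced presentation of the trivial group of length $\ell$, then*
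$$SAC(P)\le C\ell^{10}.$$
*More precisely, after at most $\ell$ initial stabilisations, $O(\ell^{10})$ moves (0)–(3) suffice to reach a standard presentation.*

No move shortens a presentation by more than $2$, so $SAC(P)\ge(\ell-1)/2$. Thus the worst-case growth is polynomial. I have not tried to optimise the exponent.

For presentations dual to triangulations, no stabilisation is needed. A *triangulation* is a gluing of tetrahedra along faces, not necessarily simplicial.

**Theorem 2.** *Let $T$ be a triangulation of $S^3$ with $n$ tetrahedra. Delete from its dual 2-complex the 2-cells dual to a spanning tree of $T^{(1)}$, and read off a presentation $P$ using any spanning tree of the dual graph. Then $AC(P)\le Cn^{10}$.*

I do not claim a bound on Pachner moves, or on $AC(P)$ for all thickenable $P$.

**Method.** We choose a suitable normal or almost normal sphere, which may be exponentially large. We study the regions along which $k$ consecutive sheets run parallel. These regions are discs (§3), and a fixed point argument shows that their boundaries have length $O(n^2)$ (§4). We use these boundaries as relators. As $k$ decreases from an exponentially large value, the relators change only polynomially often (§5). At the end they describe smaller triangulations or a collapsible complex (§6).

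Several ideas are borrowed.

- Parallel sheets are treated in bulk in [AHT] and [L2].
- Lemma 5 is the linear programming argument of Casson, Jaco–Rubinstein [JR] and Burton [Bu].
- The case $k=2$ of Lemma 6 is close to Jaco and Tollefson's characterisation of vertex spheres [JT].
- The graphs in §5 are versions of the Rauzy graphs and extension graphs of symbolic dynamics (see [B+]). Corollary 9(b) resembles counts of maximal repeats in compressed strings [PL].
- The induction in §6 is Matveev's cutting of spines [M], which is dual to the crushing of [JR].

**Quoted results.** Besides basic normal surface theory and the Lefschetz–Hopf fixed point theorem, we use the following.

**(A)** (Perelman [P].) A compact contractible 3-manifold is a ball.

**(B)** ([M, §1.1].) Let $Y$ be a *special* spine of a punctured 3-sphere. This means that every point has link a circle, a theta graph or $K_4$, that some point has link $K_4$, and that the complement of the singular graph consists of open discs. Then $Y$ is the dual 2-complex of a triangulation of $S^3$. Its tetrahedra, edges and vertices correspond respectively to the $K_4$ points, the discs and the boundary spheres.

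**(C)** (Rubinstein–Thompson; see [JR, Proposition 5.12] and [Bu, §5].) If the only normal sphere in a one-vertex triangulation of $S^3$ is the vertex link, then there is an almost normal sphere whose exceptional piece is one octagon.

**(D)** (Ostrovski [O, Theorem 1.1].) Let $U\subset\mathbb R^2$ be a closed disc and $f:U\to\mathbb R^2$ an orientation-preserving embedding. If $f$ has a periodic orbit contained in one component of $U\cap f(U)$, then $f$ has a fixed point.

## 2. Reduction to loops in the dual graph

A *loop* in a graph is an unoriented free homotopy class of closed edge paths. We represent it by a cyclically reduced path. A *family* is a finite indexed collection of loops. An *identity* among loops $r_1,\dots,r_m$ is a null-homotopic path of the form $\prod g_ir_i^{\pm1}g_i^{-1}$, with the factors in some order.

An *exchange* replaces a member $r$ of a family by a loop $r'$. It requires an identity with one factor $r$, one factor $r'$, and all remaining factors taken from the other members, with repetition allowed. Its *length* is the length of this path. Its *weight* is the largest number of times the path traverses a single edge.

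A family is *collapsible* if it can be ordered as $r_1,\dots,r_m$, and edges $e_1,\dots,e_m$ can be chosen, so that:

- the other edges form a spanning tree;
- $r_i$ crosses $e_i$ exactly once and does not cross $e_j$ for $j<i$.

It suffices to check this for unreduced representatives.

An *expansion* of a graph replaces each vertex by a tree with at most three edges. Loops in a graph correspond bijectively to loops in an expansion. A *swap* changes a spanning tree by adding one edge and removing another edge of the resulting cycle. Any forest with $j$ edges can be put into a spanning tree by at most $j$ swaps.

Let $T$ be a triangulation of $S^3$ with $n$ tetrahedra. Its dual 2-complex consists of the dual graph $\Gamma$, which has $2n$ edges, and a polygon $e^*$ for each edge $e$ of $T$. A *dual family* consists of the $n+1$ loops $\partial e^*$ with $e$ outside some spanning tree of $T^{(1)}$.

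**Proposition 3.** *Every dual family can be changed, by $O(n^5)$ exchanges of weight $O(n^4)$, into a family that is collapsible in some expansion of $\Gamma$.*

This is proved in §§3–6. We first deduce the theorems.

**Lemma 4.** *Suppose $\theta$ labels the oriented edges of $\Gamma$ by words of length at most $3$ in a basis of a free group $\mathbb F$, and induces an isomorphism $\pi_1\Gamma\to\mathbb F$. If the relators of $P$ are the words read around a dual family, then $AC(P)=O(n^{10})$.*

*Proof.* Between exchanges we keep relators cyclically reduced. We first show that an exchange of length $s$ costs $O(s)$ moves. The identity expresses the new relator as a conjugate of $w_0w_1\cdots w_m$. Here $w_0$ is a conjugate of the old relator or its inverse, the other $w_i$ are conjugates of other relators or their inverses, and the total length is $O(s)$. Turn the old relator into $w_0$. For each $i\geq 1$, turn the appropriate other relator into $w_i$, multiply by it, and restore it. Finally conjugate and reduce.

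The exchanges of Proposition 3 have length $O(n^5)$, so they cost $O(n^{10})$ moves in all. They produce loops $r_i$ of length $O(n^5)$ that are collapsible in an expansion $G$. Give the new edges of $G$ empty labels.

Let $c_i$ be the fundamental cycle of $e_i$. Then $r_i$ is a product of the $c_j^{\pm1}$ with $j\ge i$, in which $c_i$ occurs once. So, in decreasing order of $i$, an exchange of length $O(n^6)$ replaces $r_i$ by $c_i$.

We finish by Stallings folding [S]. Subdivide $G$ so that each label has at most one letter. There are $O(n)$ edges. A swap changes each fundamental cycle by at most one exchange of length $O(n)$, so it costs $O(n^2)$ moves.

An edge with empty label has distinct endpoints, since $\theta$ is injective. Put it into the tree and contract it. Similarly, two edges with the same origin and label have distinct terminal vertices. If neither is a loop edge, put both into the tree and fold them together. These contractions and folds do not alter the relators. If one of the two is a loop edge, put the other into the tree and fold. This deletes at most one letter from each other relator, which we do using the one-letter relator of the loop edge.

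After $O(n)$ steps, $G$ immerses in the standard rose and carries all of $\mathbb F$. So $G$ is that rose, and after inverting some relators the presentation is standard. ∎

Theorem 2 is a special case of Lemma 4.

*Proof of Theorem 1.* The presentation complex $K$ is contractible. Suppose the link of its vertex is disconnected. Split the vertex into one vertex for each component of the link. Since $K$ is simply connected, these vertices lie in different components of the resulting complex. So $K$ is a wedge of contractible thickenable presentation complexes, which we can treat separately. We may therefore assume that the link is connected.

By (A), a regular neighbourhood of $K$ is a ball. Its handle structure gives a Heegaard diagram $(\Sigma,\alpha,\beta)$ of $S^3$ with $\ell$ intersection points. The curves $\alpha_i$ bound the co-cores of the 1-handles of a handlebody $H$, and the curves $\beta_j$ spell the relators. Every curve contains an intersection point. The regions of $\Sigma\setminus(\alpha\cup\beta)$ are discs because the link is connected.

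So the union of $\Sigma$ and the meridian discs on both sides is a special spine of the twice-punctured sphere. By (B), it is dual to a two-vertex triangulation with $\ell$ tetrahedra, and $\Gamma=\alpha\cup\beta$. Omitting one region of $\Sigma$ leaves a dual family.

Since $\Sigma\setminus\alpha$ is connected, we can join the regions by a tree, rooted at the omitted region, that crosses only $\beta$-edges. List the boundaries of the other regions in order of distance from the root, and then list the $\alpha_i$. Call the resulting list $\sigma_1,\dots,\sigma_m$. If $\sigma_i$ bounds a region, let $e_i$ be the edge crossed by the tree on the way to its parent. Otherwise let $e_i$ be any edge of $\sigma_i$. Then $\sigma_i$ crosses $e_i$ once and crosses no earlier $e_j$. Hence $H$ collapses, starting through the omitted region, onto $\Gamma_1=\Gamma\setminus\{e_1,\dots,e_m\}$. As $\Gamma$ has rank $\ell+1$, we have $m\le\ell$.

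Push the $\alpha$-discs slightly off themselves. Label each edge of $\Gamma$ by the word, of length at most $2$ in the generators $x$ of $P$, that records its intersections with these discs. This labelling induces an isomorphism $\pi_1\Gamma_1\to\pi_1H=\mathbb F(x)$. It reads the relators of $P$ around the $\beta_j$, and freely trivial words around the $\sigma_i$. Prefix the label of $e_i$ with a new letter $y_i$. The resulting labelling $\theta$ induces an isomorphism $\pi_1\Gamma\to\mathbb F(x,y)$.

Now stabilise $P$ by $y_1,\dots,y_m$. While $y_j$ is a relator, inserting $y_j^{\pm1}$ anywhere in another relator of length $O(\ell)$ costs $O(\ell)$ moves. Use such insertions to turn the original relators into the words $\theta(\beta_j)$.

Next, for $i=1,\dots,m$ in turn, change the relator $y_i$ into $\theta(\sigma_i)$ in the same way. This is possible because deleting the letters $y_j^{\pm1}$ with $j>i$ from $\theta(\sigma_i)$ leaves a word $uy_i^{\pm1}v$ with $uv$ freely trivial. There are $O(\ell)$ insertions altogether, so this preparation costs $O(\ell^2)$ moves. Apply Lemma 4, and then destabilise $\ell$ times. ∎

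## 3. A rigid sphere and its windows

Fix a triangulation $T$ of $S^3$ with $n$ tetrahedra. Call quadrilaterals and octagons *middle discs*. Call a sphere *admissible* if it is normal and not a vertex link, or almost normal with one octagon.

Once at most one middle type is fixed in each tetrahedron, the non-negative integer solutions of the matching equations correspond to embedded surfaces, possibly with several parallel octagons. The Euler characteristic $\chi$ is linear in the solution.

**Lemma 5.** *If there is an admissible sphere $S_0$, then there is an admissible sphere $S$, using only middle types of $S_0$, such that:*

*(a) every real solution of the matching equations that uses only triangles and middle types of $S$ is a linear combination of $S$ and vertex links;*

*(b) $S$ has $2^{O(n)}$ discs.*

*Proof.* A solution whose middle coordinates vanish is a combination of vertex links. Call a non-negative solution *reduced* if, at each vertex of $T$, some triangle coordinate is zero. A surface is reduced exactly when none of its components is a vertex link. Any solution with non-negative middle coordinates can be made reduced by adding a real combination of links.

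Choose $S$ with a minimal set of middle types. Consider the cone of non-negative middle coordinate vectors of the solutions in (a). If (a) fails, this cone has dimension at least $2$, so its extreme rays have smaller support than $S$. We obtain reduced integer solutions $u_i$, each with fewer middle types, such that
$$\sum_i u_i=mS+\sum_v c_vL_v,\qquad m>0,$$
where $L_v$ is the link of the vertex $v$. Since $S$ is reduced, $c_v\ge0$.

Let $o$ count octagons. The functional $\chi-o$ is positive on $S$ and on links. So it is positive on some component of some $u_i$. Closed surfaces in $S^3$ are orientable, so this component is an admissible sphere. This contradicts minimality and proves (a).

By (a) and reducedness, the solutions supported on the disc types of $S$ form a line. By Cramer's rule, its primitive positive integer vector $u$ has entries $2^{O(n)}$. The surface $u$ is two-sided, so its multiples are unions of parallel copies. Hence $S=u$. ∎

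Fix such an $S$ until the end of §5. Let $q_\Delta$ be its number of middle discs in the tetrahedron $\Delta$. Let $F$ be the union of $S$ with infinitely many parallel copies of each vertex link, converging to the vertex. The cells of $F$ fall into linearly ordered *stacks*:

- On each edge, the points of $F$ form a bi-infinite stack.
- In each face, there are three half-infinite stacks of arcs around a central *hexagon*. This gives $6n$ stacks of arcs in all.
- In each tetrahedron, there are four half-infinite stacks of triangles and a stack of $q_\Delta$ middle discs.

A *$k$-window* is a set of $k$ consecutive members of a stack. The $k$-windows of points, arcs and discs are the vertices, edges and 2-cells of a complex $W_k$. In particular $W_1=F$. A *directed* window is a window with one of its two orders, read from left to right. Directed windows form a double cover $\vec W_k$ of $W_k$.

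Taking the subwindow in a fixed position is an injective cellular map $\vec W_k\to\vec W_j$. In particular, each component $\Omega$ of $\vec W_k$ has $k$ embeddings $s_0,\dots,s_{k-1}$ into spheres of $F$, called its *sheets*. Along each sheet, the direction gives a constant co-orientation. A *link sphere* is a component formed by $k$ consecutive copies of one vertex link.

Let $\Omega_L$ and $\Omega_R$ be the subcomplexes of $\Omega$ consisting of the windows that extend by one member on the left and on the right, respectively. Their components are copies of components of $\vec W_{k+1}$. The components of $\Omega_L\cap\Omega_R$ are copies of components of $\vec W_{k+2}$, and every such component arises in this way.

Every vertex extends both ways. Every other cell extends at least one way, unless it is an entire stack of middle discs. We call such a 2-cell a *crossing*. Thus each $\Delta$ with $q_\Delta>0$ has exactly one crossing, and it lies in $W_{q_\Delta}$.

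**Lemma 6.** *For $k\ge2$, every component of $\vec W_k$ is contractible or is a link sphere. Moreover, $q_{\Delta_0}=1$ for some tetrahedron $\Delta_0$.*

*Proof.* We use finite chains with real coefficients. First we show that $H_1(W_2)=0$.

Colour the regions between the spheres of $F$ alternately black and white, and orient $F$ as the boundary of the black regions. Consecutive parallel discs then have opposite orientations. Let $\iota:C_*(W_2)\to C_*(F)$ send a window to the sum of its two members, oriented in parallel. This is a chain map, and it is injective because stacks are linearly ordered.

For a 2-chain $y$, let $\nu(y)$ be the vector obtained by summing its coefficients over each stack, using the orientation of $F$. Then $y$ is in the image of $\iota$ exactly when $\nu(y)=0$.

Let $z$ be a 1-cycle of $W_2$. Since $H_1(F)=0$, we can write $\iota z=\partial y$. Given a stack of arcs, orient each arc as part of the boundary of the disc on one fixed side of the face. These orientations alternate, so the coefficients of $\iota z$ sum to zero over the stack. The vanishing of the same sum for $\partial y$ is the matching equation for $\nu(y)$ at this stack.

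By Lemma 5(a), we can therefore subtract a 2-cycle of $F$ from $y$ to arrange $\nu(y)=0$. Then $y=\iota u$ for some $u$, and injectivity gives $z=\partial u$. So $H_1(W_2)=0$.

Each component of $W_2$, and hence of $\vec W_2$, now has positive Euler characteristic. A component of $\vec W_2$ embeds in a sphere, so it is contractible or a whole sphere. In the second case, since $\mathbb{RP}^2$ does not embed in $S^3$, its sheets are two distinct normally parallel components of $F$. It is then a link sphere. This settles $k=2$.

We proceed by induction. Let $\Omega$ be a component of $\vec W_k$ with $k\geq1$, and let $A$ and $B$ be components of $\Omega_L$ and $\Omega_R$. We must examine the components of $A\cap B$. If $\Omega$ is a link sphere, then one of $A,B$ is all of $\Omega$, and the conclusion follows. Otherwise $A$ and $B$ are contractible. By Mayer–Vietoris, $H_1(A\cap B)=0$ provided $A\cup B$ is not a whole sphere. The components of the planar complex $A\cap B$ are then contractible.

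It remains to exclude $A\cup B=S$ when $k=1$. The component of $\vec W_2$ corresponding to $A$ has a second sheet $A'$. If $A'$ lies in a link, then $A$ contains no middle disc. If $A'\subset S$, then $A'$ is also a component of $\Omega_L$, because $S$ separates. It differs from $A$, since a finite contractible complex has no free involution. In this case $A$ contains at most half of the middle discs and at most half of the vertices of $S$.

The same alternatives hold for $B$. If $A\cup B=S$, counting middle discs shows that the second alternative holds for both. Counting vertices then shows that $A$ and $B$ are disjoint, which contradicts the connectedness of $S$.

Finally, suppose that no $q_\Delta$ equals $1$. Then $S=\Omega_L\cup\Omega_R$ for $\Omega=S$. Mayer–Vietoris embeds $H_2(S)$ in $H_1(\Omega_L\cap\Omega_R)=0$, which is impossible. ∎

Fix such a $\Delta_0$. Reversal of direction preserves no component of $\vec W_k$. This is clear for $S$ and for link spheres, and contractible components have no free involution. So each component of $W_k$ can be directed in exactly two ways.

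**Discs and walls.** For a component $\Omega$ of $W_k$, take a copy of the polygon $e^*$ for each vertex of $\Omega$ on the edge $e$. Glue sides in pairs as prescribed by the edges of $\Omega$. The result is a compact surface $D(\Omega)$ with a cellular map to the dual complex of $T$.

A cycle of corners closes up exactly when it follows $k$ consecutive parallel curves in the boundary of a tetrahedron. So interior vertices of $D(\Omega)$ correspond to 2-cells of $\Omega$, and $D(\Omega)$ deformation retracts onto $\Omega$. Hence $D(\Omega)$ is a disc, unless $\Omega$ is $S$ or a link sphere. We also use the word *crossing* for the vertex of $D(\Omega)$ corresponding to a crossing.

The boundary of $D(\Omega)$ gives a loop $\partial\Omega$ in $\Gamma$, which is trivial for a sphere. Write $\operatorname{per}(\Omega)$ for the number of boundary edges. A boundary edge corresponds to a window on a side of a face that straddles the hexagon. There are $6n$ sides of faces, each with $k-1$ such windows. Therefore
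$$\sum_{\Omega\subset\vec W_k}\operatorname{per}(\Omega)=12n(k-1).\tag{1}$$

For directed $\Omega$, an interior edge of $D(\Omega)$ is a *left wall* if its window of arcs does not extend on the left. *Right walls* are defined similarly. No edge is both. Each stack of arcs gives one wall, so there are $6n$ walls in $W_k$ altogether.

Cutting $D(\Omega)$ along its left walls gives the surfaces $D(A)$ for the components $A$ of $\Omega_L$. The analogous statements hold for right walls and $\Omega_R$, and for all walls and $\Omega_L\cap\Omega_R$. An interior vertex meeting both kinds of wall is a crossing.

## 4. The discs have short boundaries

**Lemma 7.** *Let a sphere be tiled by discs, three meeting at each vertex, and give each edge length $1$. Let $U$ be a closed disc that is a union of tiles. Let $\psi$ be an orientation-preserving embedding of $U$ in the sphere, taking tiles to tiles and edges isometrically to edges. Suppose that $\psi$ has no fixed point and that $U\cup\psi U$ is not the whole sphere.*

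*If $\gamma$ is a path from a point $x$ to $\psi x$, and $\gamma,\psi\gamma,\dots,\psi^{m-1}\gamma$ all lie in $\operatorname{int}U$, then $|\partial U|\ge m$.*

*Proof.* We may work in the plane. We use induction on $m$, the case $m=1$ being clear.

Let $V$ be the closure of the component of $\operatorname{int}U\cap\psi^{-1}(\operatorname{int}U)$ containing the connected set $\gamma\cup\dots\cup\psi^{m-2}\gamma$. It is a union of tiles, hence a subsurface. It is a disc, because any Jordan curve in $\psi V$ bounds a disc lying in both $U$ and $\psi U$. Every point of $\partial V$ lies in $\partial U$ or is mapped into $\partial U$ by $\psi$.

By Brouwer's fixed point theorem, $V\ne U$. If $\partial V$ met $\partial U$ in at most one point, then $\psi(\partial V)=\partial U$, and so $\psi V=U$. This is impossible because $V$ has fewer tiles than $U$.

So $U$ is obtained from $V$ by attaching discs, which we call *lunes*. Each lune is bounded by an inner arc $I\subset\partial V$ and an outer arc $J\subset\partial U$, and $\psi I\subset\partial U$. If some lune has $|I|<|J|$, remove it. This leaves a disc containing $V$ with strictly shorter boundary, and induction finishes the proof.

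Suppose instead that $|I|\ge|J|$ for every lune. Choose a retraction $\rho:U\to V$ that sends each lune to its inner arc and maps $J$ to $I$ with constant speed. Put $f=\psi\rho:U\to U$.

A fixed point $z$ of $f$ is not in $V$. Since $f$ maps lunes into $\partial U$, the point $z$ is interior to an outer arc $J$. The map $f|_J:J\to\partial U$ has constant slope $|I|/|J|\ge1$. It preserves orientation, because $\psi$ does and $\psi V\subset U$. If the slope were $1$, then $f$ would fix the endpoints of $J$, which lie in $V$. So the slope exceeds $1$.

Near $z$, the map $f$ takes values in $J$. Hence $z$ is an isolated fixed point, and its index equals its index for $f|_J$, which is $-1$. But the indices sum to $1$ by the Lefschetz–Hopf theorem. This is a contradiction. ∎

**Lemma 8.** *Put $\mu=400n$. If a directed $k$-window of points and its translate by $d\ge1$ places lie in the same component of $\vec W_k$, then $k<\mu d$.*

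*Proof.* We first set up the maps to which Lemma 7 and (D) will be applied. Tile $S$ by the handle decomposition that thickens its cell structure. Three tiles meet at each vertex, and each 2-handle has at most $16$ sides.

Let $\Omega$ be a component of $\vec W_j$, with $j>p\ge1$. Suppose that its sheets $s_0$ and $s_p$ lie in $S$ with the same co-orientation. By Lemma 6, the handles of the cells of $s_0\Omega$ form a disc $U$. The map $s_ps_0^{-1}$ thickens to an orientation-preserving embedding $\psi:U\to S$ that respects the tiling.

This map sends each handle to a different handle of the same index, so it has no fixed point. Neither $U$ nor $\psi U$ contains the handle of the middle disc of $\Delta_0$. Finally, $\partial U$ has $\operatorname{per}(\Omega)$ edges adjoining 1-handles outside $U$, and between successive such edges it follows a single 2-handle. So
$$|\partial U|\le16\operatorname{per}(\Omega).\tag{2}$$

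Now take a counterexample with $d$ minimal. Number the points on the directed edge as $z_i$, so that the two windows start at $z_0$ and $z_d$. Let $\gamma$ be an edge path in $\vec W_k$ joining them.

For $0\le i<k$, the path $\gamma_i=s_i\gamma$ joins $z_i$ to $z_{i+d}$ and preserves co-orientation. A directed edge crosses a copy of a link at most once in each direction. So all these points lie in $S$.

Let $\Omega(j,i)$ be the component containing the directed $j$-window that starts at $z_i$. Taking subwindows along $\gamma$ gives
$$\Omega(j,i)=\Omega(j,i+d)\qquad(0\le i\le k-j).$$
Thus $\Omega(d+1,i)$, for $0\le i<k$, is part of a bi-infinite $d$-periodic sequence. Let $p$ be the least period of that sequence, so that $p$ divides $d$.

*Case 1: $p=d$.* The component $\Omega(2d,i)$ determines the $d$ consecutive terms $\Omega(d+1,i),\dots,\Omega(d+1,i+d-1)$. So the components $\Omega(2d,i)$ with $0\le i<d$ are distinct. By (1), one of them, say $\Omega=\Omega(2d,i)$, has $\operatorname{per}(\Omega)\le24n$.

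Form $U$ and $\psi$ from the sheets $s_0$ and $s_d$ of $\Omega$. For $0\le m\le\mu-3$, we have $i+md+2d\le k$. Hence the paths $\gamma_{i+md}=\psi^m\gamma_i$ lie in $s_0\Omega\subset\operatorname{int}U$. Lemma 7 and (2) give $\mu-2\le384n$, which is false.

*Case 2: $p<d$.* Then $2p+1\le d+1$. Put $\Omega=\Omega(p+1,0)$ and $\Omega'=\Omega(2p+1,0)$. Taking initial subwindows, we obtain
$$\Omega(p+1,mp)=\Omega,\qquad \Omega(2p+1,mp)=\Omega'\qquad(0\le m\le d/p).$$
Form $U$ and $\psi$ from the sheets $s_0$ and $s_p$ of $\Omega$. Then $\psi\gamma_0=\gamma_p$, and $\psi z_{mp}=z_{(m+1)p}$ in this range. The connected set $s_p\Omega'$ contains $z_p,z_{2p},\dots,z_d$. It lies in $s_0\Omega\cap s_p\Omega\subset U\cap\psi U$.

We claim that $\gamma_0$ meets $\gamma_p$. We use the perturbation trick of Franks [F]. If the paths are disjoint, an embedded arc in $\gamma_0$ from $z_0$ to $z_d$ has an open disc neighbourhood $N\subset U$ with $N\cap\psi N=\varnothing$. Let $b\ge1$ be least with $z_{bp}\in N$, so that $b\le d/p$. Choose a homeomorphism $h$, compactly supported in $N$, with $h(z_{bp})=z_0$.

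The embedding $\psi h$ has image $\psi U$. It has no fixed point, since it moves $N$ off itself and equals $\psi$ elsewhere. But it has the periodic orbit $z_p,\dots,z_{bp}$ in one component of $U\cap\psi U$. This contradicts (D) and proves the claim.

So there are vertices $y,y'$ of $\gamma$ with $s_py=s_0y'$. The co-orientations agree, so $y'$ is the translate of $y$ by $p$ places. Since $k\ge\mu p$, this contradicts the minimality of $d$. ∎

Let $k_0$ be one more than the largest number of points of $S$ on an edge. By Lemma 5(b), $\log k_0=O(n)$. Direct every component of every $W_k$, in such a way that **a component with a right wall also has a left wall**. This is possible because reversing direction interchanges the two kinds of wall.

**Corollary 9.** *(a) Every component of every $W_k$ has $\operatorname{per}(\Omega)=O(n^2)$.*

*(b) The total number of right walls in $W_1,\dots,W_{k_0}$ is $O(n^4)$.*

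*Proof.* (a) On each of the $12n$ directed sides of faces, the windows straddling the hexagon are $k-1$ consecutive translates. By Lemma 8, at most $\mu$ of them lie in a given directed component.

(b) Fix two stacks of arcs $a,b$, and choose for each a side of its face that it meets. On the side chosen for $a$, let $x_k$ be the directed $k$-window of endpoints of $a$ that starts next to the hexagon. On the side chosen for $b$, let $y_k$ be the directed $k$-window of endpoints of $b$ that ends next to the hexagon. If $a$ gives a left wall and $b$ a right wall of the same component of $W_k$, then $x_k$ and $y_k$ lie in the same component of $\vec W_k$.

Suppose this happens for both $k$ and $k'>k$. Taking initial subwindows at level $k'$ shows that $x_k$, and hence $y_k$, lies in the same component as the initial $k$-window of $y_{k'}$. The translate of this last window by $k'-k$ places is $y_k$. Lemma 8 gives $k'>(1+1/\mu)k$.

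So each of the $36n^2$ pairs $(a,b)$ occurs for $O(\mu\log k_0)=O(n^2)$ values of $k\le k_0$. By our choice of directions, every right wall is counted. ∎

## 5. Descending through the scales

Let $R_k$ be the graph whose vertices are the components of $W_k$ and whose edges are the components $X$ of $W_{k+1}$. The two ends of $X$ are obtained by deleting its first or its last sheet. Label $X$ by the loop $\partial X$.

This is a finite graph with one ray attached for each vertex of $T$. The rays consist of link spheres and have trivial labels. A *cotree family* of a connected labelled graph consists of the labels of the edges outside a spanning tree.

**Lemma 10.** *The graph $R_{k_0}$ is connected, and every dual family is a cotree family of it.*

*Proof.* Put $k=k_0$. On each edge $e$ of $T$, the $k$-windows and $(k+1)$-windows are the vertices and edges of a line. The graph $R_k$ is a quotient of the union of these lines.

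A window containing link points from both ends of $e$ straddles every adjacent hexagon. So it is a component by itself, with boundary $\partial e^*$. Choose one such $(k+1)$-window $c_e$, and orient the rest of the line away from it.

Every window under consideration contains a link point. If its link points all come from one end of $e$, then the orientation points towards that end. This description is the same throughout its component, and the entire component extends in that direction, since consecutive copies of a link are parallel.

Consequently the orientations descend to $R_k$ with the edges $c_e$ deleted, and there every vertex has exactly one outgoing edge. Every forward path runs out along a ray. So this graph is a forest with one component for each vertex of $T$. Contracting these components turns $R_k$ into $T^{(1)}$, with $e$ labelled by $\partial e^*$. ∎

A *network* is a connected graph with edges labelled by loops in $\Gamma$, such that:

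- it is a finite graph of rank at most $n+1$, with at most $4n$ trivially labelled rays attached;
- every vertex has valence at least $2$;
- at each vertex there is an identity using the label of each incident half-edge once, in which all loops and conjugating paths have length $O(n^2)$.

The next lemma is analogous to the edge swap lemma for dual trees in [L1].

**Lemma 11.** *A swap in a network changes the cotree family by at most one exchange, of weight $O(n^4)$.*

*Proof.* Suppose $e'$ enters the tree $\tau$ and $e$ leaves it. Let $\tau_1$ be a component of $\tau\setminus e$. It contains exactly one end of each of $e$ and $e'$.

The two labels at a bivalent vertex are equal, so chains of bivalent vertices may be suppressed. If $\tau_1$ has only bivalent vertices, the family does not change. By Euler characteristic, the vertices of valence at least $3$ have total valence $O(n)$.

Combine the identities at these vertices of $\tau_1$. To do so, solve one identity for the label of a connecting tree edge and substitute the result into the next. Discard the trivial labels of rays. Each substitution lengthens conjugating paths by $O(n^2)$.

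The result has $O(n)$ factors, each of length $O(n^3)$. It involves $e$ once, $e'$ once, and otherwise only other edges outside $\tau$. This is the required exchange. ∎

If $q_\Delta>0$, the middle discs of $\Delta$ separate two of its hexagons from the other two. Call the corresponding faces, and their dual half-edges, *upper* and *lower*. Let $\widehat\Gamma$ be the expansion of $\Gamma$ that replaces each such vertex $\Delta$ by an edge $\epsilon_\Delta$, with the upper half-edges at one end and the lower ones at the other. A path crosses $\epsilon_\Delta$ exactly when it turns between an upper and a lower half-edge.

**Lemma 12.** *Let $\Omega$ be a component of $W_k$. Let $z$ be a vertex of $D(\Omega)$ lying over a tetrahedron $\Delta$ with $q_\Delta\ge k$.*

*(a) If $z$ is a crossing, its upper edges are walls of one kind and its lower edges are walls of the other kind.*

*(b) Otherwise, the walls and boundary edges at $z$ are all upper or all lower.*

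*Proof.* One side of the middle stack borders the upper hexagons along all its upper arcs. The other side borders the lower hexagons along all its lower arcs. This gives (a).

For (b), the windows at all corners around $z$ lie on the same $k$ successively adjacent discs of $F\cap\Delta$. If an edge at $z$ is a wall or a boundary edge, one of these discs borders the hexagon in the corresponding face. Suppose this happens for both an upper and a lower face. Each middle disc separates those two hexagons, so the $k$ discs include the whole middle stack. As $q_\Delta\ge k$, they are exactly that stack, and $z$ is a crossing. ∎

**Proposition 13.** *By $O(n^4)$ exchanges of weight $O(n^4)$, any dual family can be changed into the union of a cotree family of $R_1$ and loops $u_1,\dots,u_t$ with the following property.*

*The tetrahedra other than $\Delta_0$ with $q_\Delta>0$ can be listed as $\Delta_1,\dots,\Delta_t$ so that $u_i$ crosses $\epsilon_{\Delta_i}$ exactly once and does not cross $\epsilon_{\Delta_j}$ for $1\le j<i$.*

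*Proof.* We start from Lemma 10 and pass from $R_{k+1}$ to $R_k$, for $k=k_0-1,\dots,1$. Along the way we set aside the loops $u_i$, which take no further part in the exchanges.

*Ordering the walls.* Fix $k$. For a component $\Omega$ of $W_k$, write $\mathcal L$ and $\mathcal R$ for the unions of its left and right walls. A link sphere has no right walls, by our choice of directions, and needs no ordering.

If $D(\Omega)$ is a disc, put $Z_0=\partial D(\Omega)$. If $\Omega=S$, let $Z_0$ be the crossing of $\Delta_0$, which lies on both $\mathcal L$ and $\mathcal R$. Cutting along $\mathcal L$, or along $\mathcal R$, produces discs. So $Z_0\cup\mathcal L$ and $Z_0\cup\mathcal R$ are connected. Order the right walls so that each has an endpoint on $Z_0$ or on an earlier right wall.

*Intermediate graphs.* For each $\Omega$, choose an initial segment $\mathcal R'$ of its right walls. Define a graph as follows.

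- Its vertices are the pieces $A$ obtained by cutting each $D(\Omega)$ along $\mathcal L$, and the pieces $B'$ obtained by cutting it along $\mathcal R'$.
- It has an *inner edge* for each piece $E$ obtained by cutting along $\mathcal L\cup\mathcal R'$. This edge is labelled $\partial E$ and joins the pieces $A$ and $B'$ containing $E$.
- It has an *outer edge*, labelled $\partial X$, for each component $X$ of $W_{k+1}$. Each end of $X$ identifies $D(X)$ with a piece $A$ cut out by $\mathcal L$, or with a piece $B$ cut out by all of $\mathcal R$. Attach that end to $A$, or to the vertex $B'$ containing $B$, respectively.

If $\mathcal R'=\mathcal R$ everywhere, each vertex meets exactly one outer half-edge, and contracting the outer edges gives $R_{k+1}$. If $\mathcal R'=\varnothing$ everywhere, the inner edges form disjoint stars, and contracting them gives $R_k$.

These graphs have the identities required of a network. All pieces are discs or uncut spheres. By Corollary 9(a), the boundary and walls of $D(\Omega)$ have $O(n^2)$ edges in all. When a disc or sphere is cut into discs, its boundary loop is a product of conjugates of theirs, each used once. As in van Kampen's lemma, the conjugating paths can be chosen with length linear in the number of edges.

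At $A$, this expresses $\partial A$ in terms of the loops $\partial E$. At $B'$, it expresses $\partial B'$ both in terms of the loops $\partial E$ and in terms of the loops $\partial B$. These are the required identities. Every vertex meets both an inner and an outer edge. The steps below preserve connectedness and never increase the rank, which starts at $n+1$. So all the graphs we encounter are networks.

*Removing a wall.* Start with $\mathcal R'=\mathcal R$ and with all outer edges in the tree. Remove the right walls one at a time, in reverse order. Suppose $w$ is being removed, and let $\mathcal R'$ denote what remains afterwards. Put $Z=Z_0\cup\mathcal R'$. Both $Z$ and $Z\cup\mathcal L$ are connected. One end of $w$ lies on $Z$; call the other end $z$. Let $E$, $A$ and $B'$ be the pieces containing $w$ after its removal. There are three cases.

1. *$z\notin Z\cup\mathcal L$.* Then $w$ is only a slit in $E$ and in $B'$. The labelled graph does not change.

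2. *$z\in Z$.* Then $w$ cuts $B'$ into $B'_1,B'_2$ and cuts $E$ into $E_1,E_2$. The edges $E_1,E_2$ form a path from $B'_1$ through $A$ to $B'_2$. Put both into the tree, using at most two swaps. Contracting this path gives the same labelled graph as contracting $E$ after the removal of $w$. So our family is a cotree family of the new network.

3. *$z\in\mathcal L\setminus Z$.* Then $z$ is the crossing of some tetrahedron $\Delta$. The wall $w$ cuts $E$ into $E_1,E_2$ but does not separate $B'$. So $E_1,E_2$ are parallel edges from $A$ to $B'$, and removing $w$ merges them. Put $E_2$ into the tree, using at most one swap. Then $E_1$ is outside the tree. Set aside $\partial E_1$ as the next loop $u_i$, and put $\Delta_i=\Delta$. The remaining loops are a cotree family of the new network, with $E$ in the tree.

When no right walls remain, every vertex $A$ is bivalent and its two edges have the same label. If its inner edge is outside the tree, swap it with its outer edge. This does not change the family, so it requires no exchange. Now contract all inner edges to obtain a cotree family of $R_k$.

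*Cost.* We have used at most two exchanges per right wall. Corollary 9(b) and Lemma 11 give the stated bounds.

*The loops set aside.* Each crossing other than that of $\Delta_0$ occurs in case 3 exactly once, when its last remaining right wall is removed. At that moment exactly two corners at $z$ lie between a left wall and a right wall. One belongs to $E_1$ and the other to $E_2$. By Lemma 12, $u_i$ therefore crosses $\epsilon_{\Delta_i}$ exactly once.

For $1\le j<i$, we have $q_{\Delta_j}\ge k$. The crossing of $\Delta_j$ either does not lie in this $D(\Omega)$ or has already lost all its right walls. By Lemma 12 again, $u_i$ does not cross $\epsilon_{\Delta_j}$. ∎

## 6. Proof of Proposition 3

Suppose first that $T$ has an admissible sphere. Choose $S$ by Lemma 5, taking it normal if possible, and apply Proposition 13. We interpret the resulting cotree family of $R_1$.

Let $M^+$ and $M^-$ be the closures of the two complementary regions of $F$ adjacent to $S$. They are punctured 3-spheres. The triangulation cuts $M^\pm$ into balls, and the dual complex $Y^\pm$ is a spine of $M^\pm$. It has a vertex in each piece of a tetrahedron, an edge through each piece of a face, and a polygon through each segment of an edge.

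Join these polygons across the edges and vertices that lie between parallel arcs and parallel discs. This gives exactly the discs $D(X)$, for the contractible components $X$ of $W_2$. The remaining edges pass through the hexagons. They form connected graphs $\Gamma^\pm\subset Y^\pm$, and
$$\Gamma^+\sqcup\Gamma^-=\widehat\Gamma\setminus\{\epsilon_\Delta:q_\Delta>0\}.$$
Since $q_{\Delta_0}=1$, the edge $\epsilon_{\Delta_0}$ joins $\Gamma^+$ to $\Gamma^-$.

Apart from its rays, $R_1$ is the union of two graphs meeting only at the vertex $S$. Each has a vertex for each boundary sphere of $M^\pm$ and an edge for each disc of $Y^\pm$. So our cotree family splits into cotree families $\mathcal F^\pm$ of these two graphs.

Let $Y_0^\pm$ be $\Gamma^\pm$ together with the discs of $\mathcal F^\pm$. It is a spine of the manifold obtained by drilling tunnels that join the boundary spheres of $M^\pm$ in the pattern of a tree. This manifold is the complement of a ball in $S^3$, so $Y_0^\pm$ is contractible.

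It suffices to make each $\mathcal F^\pm$ collapsible. Indeed, list $u_1,\dots,u_t$ first, paired with the edges $\epsilon_{\Delta_1},\dots,\epsilon_{\Delta_t}$, and then list the two collapsible families. The edges left over form two trees joined by $\epsilon_{\Delta_0}$. So the whole family is collapsible.

**Case 1: some normal sphere is not a vertex link.** Then $S$ is normal. A tetrahedron with $q_\Delta=0$ contributes one vertex to $\Gamma^+\sqcup\Gamma^-$, with link $K_4$ in the spine. A tetrahedron with $q_\Delta>0$ contributes two bivalent vertices, each with link a theta graph.

If $\Gamma^\pm$ is a circle, the contractibility of $Y_0^\pm$ shows that $\mathcal F^\pm$ is a single loop going once around it. This family is collapsible.

Otherwise $Y^\pm$ is special. By (B), $\mathcal F^\pm$ is a dual family for a triangulation of $S^3$ with $n^\pm$ tetrahedra, and we apply induction to it. Taking $n^\pm=0$ for a circle, we have $n^++n^-\le n-1$.

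Subdividing edges does not change the weight of an exchange. Neither does mapping $\Gamma^\pm$ to $\Gamma$, since this map is injective on edges. The induction expands only vertices with $q_\Delta=0$, so its expansions combine with $\widehat\Gamma$ to give an expansion of $\Gamma$.

**Case 2: every normal sphere is a vertex link.** We show that no further exchanges are needed.

If $T$ has one vertex, then $S$ exists by (C) and contains an octagon. Let $Y_0$ be either of $Y_0^\pm$. One vertex of $Y^\pm$ lies next to the octagon. Its link consists of two normal curves of length $3$ joined by an arc. Expand this vertex into an edge separating the two curves. The new edge is crossed just once, by the polygon corresponding to the arc. Doing this on both sides replaces the octagon's vertex of $\Gamma$ by a tree with three edges.

If $T$ has several vertices, we do not use Proposition 13. Instead put $S=\varnothing$, let $F$ consist of the copies of the links, and let $Y_0$ be $\Gamma$ with the polygons of the given dual family. This complex is contractible by the same drilling argument.

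In either situation, collapse whole discs of $Y_0$ through free edges for as long as possible. Call the resulting contractible complex $Y_1$. If no disc remains, then $Y_1$ is a tree and the family is collapsible. Suppose that a disc remains. The boundary $S'$ of a thin regular neighbourhood of $Y_1$ is then a sphere that meets $T^{(1)}$ and is disjoint from $F$.

Since $Y_1$ has no free edge, it meets each face in isolated points, normal arcs and tripods. For the same reason, it does not contain the polygon of the joining arc next to an octagon. So each component of its intersection with the boundary of a tetrahedron is either a point or a subgraph without leaves of one of the following:

- a normal curve of length $3$ or $4$;
- a theta graph whose cycles have lengths $3,3,4$;
- the graph $K_4$.

Hence $S'$ meets the boundary of each tetrahedron in normal curves of length $3$ or $4$ and in circles inside faces.

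Compress $S'$, in the complement of $F\cup T^{(1)}$, to remove those circles and to make its pieces in the tetrahedra discs. Discard components that miss $T^{(1)}$. At least one normal sphere $L$ remains. It meets edges of $T$ only in segments dual to polygons of $Y_1$.

By hypothesis, $L$ links a vertex $v$, so it bounds a ball made of corners of tetrahedra at $v$. This ball misses $S$: if $S$ is non-empty, it is connected, disjoint from $L$, and contains an octagon. The ball also misses the links of other vertices. So $L$ meets every segment lying immediately outside the outermost copy of the link of $v$.

All the discs adjacent to that boundary sphere therefore belong to $Y_1$. But one of them corresponds to an edge of the spanning tree, since the tree joins this boundary sphere to $S$ or to another vertex. That disc was omitted from $Y_0$. This contradiction completes Case 2.

**Counting.** Choose $C_1$ so that Proposition 13 uses at most $C_1n^4$ exchanges, each of weight at most $C_1n^4$. By induction, the total number of exchanges is at most
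$$C_1n^4+C_1(n^+)^5+C_1(n^-)^5\le C_1n^4+C_1(n-1)^5\le C_1n^5,$$
and each has weight at most $C_1n^4$. This proves Proposition 3, and hence Theorems 1 and 2. ∎
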